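\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\restate}[2]{\medskip\noindent{\bf #1 (restated).} {\sl #2}\medskip}

\begin{document}

\title{Clique densities, locally dense graphons,\\ and Ramsey numbers of bounded-degree graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
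\maketitle

\begin{abstract}
Given a graph $H$ with $n$ vertices and maximum degree $\Delta$, we prove that $t(H,W)\ge t(K_m,W)^{n/(m-2\Delta)}$ for every graphon $W$ and every $m>2\Delta$, together with a corresponding embedding theorem. We use this to show that the Ramsey number of $H$ is at most $2^{16\Delta}n$, which is optimal apart from the constant $16$. For $d$-degenerate $H$, we prove that $t(H,W)\ge p^{O(dn)}$ in every locally $p$-dense graphon, and that the Ramsey number of $H$ is at most $2^{O(d^2)}n$.
\end{abstract}

\noindent{\sc Keywords:} quasi-randomness, graph limits, locally dense graphs, Ramsey numbers.

\section{Introduction}

Closing a gap left by Graham, R\"odl and Ruci\'nski~\cite{GRR} and by Conlon, Fox and Sudakov~\cite{CFS12}, we prove that every graph $H$ with $n$ vertices and maximum degree $\Delta$ has Ramsey number
\begin{equation}\label{eq:ramsey}
r(H)\le 2^{16\Delta}\,n .
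\end{equation}
Here $r(H)$ is the least $N$ such that every two-coloring of the edges of $K_N$ contains a monochromatic copy of $H$. We arrive at \eqref{eq:ramsey} through a question about quasi-random graphs: how much does a \emph{lower bound} on one subgraph count say about the other subgraph counts?

A \emph{graphon}~\cite{LS} is a symmetric measurable function $W:[0,1]^2\to[0,1]$. The density in $W$ of a graph $F$ on $\{1,\ldots,k\}$ is
$$t(F,W)=\int_{[0,1]^k}\prod_{ij\in E(F)}W(x_i,x_j)\,dx_1\cdots dx_k .$$
The $p$-quasi-random graph sequences of Thomason~\cite{Tho} and of Chung, Graham and Wilson~\cite{CGW} are those that converge to the constant graphon $p$. Let $\lambda$ denote Lebesgue measure. By a theorem of Simonovits and S\'os~\cite{SS}, if $F$ has an edge, $p>0$, and
\begin{equation}\label{eq:hereditary}
\int_{A^k}\prod_{ij\in E(F)}W(x_i,x_j)\,dx_1\cdots dx_k=p^{|E(F)|}\lambda(A)^k
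\end{equation}
for all measurable $A$, then $W=p$ almost everywhere. Thus the counts of one graph determine the counts of all graphs. Janson and S\'os~\cite{JS} studied the analogous condition for products of disjoint sets of prescribed measures. Hatami, Hatami and Li~\cite{HHL} determined the functions whose averages over these products vanish, and the conjectures on such counts in these two papers were recently proved by Wang, Wang and Yue~\cite{WWY}.

All of these results start from exact counts. In applications, and in Ramsey theory in particular, one usually has only lower bounds. The basic one-sided form of \eqref{eq:hereditary} is the following.

\begin{definition}
Let $0<p\le 1$. A graphon $W$ is \emph{locally $p$-dense} if $\int_{A\times A}W\ge p\,\lambda(A)^2$ for every measurable $A\subseteq[0,1]$.
\end{definition}

Kohayakawa, Nagle, R\"odl and Schacht~\cite{KNRS} asked whether this implies $t(H,W)\ge p^{|E(H)|}$ for every $H$. The inequality has been proved for cliques, odd cycles and several other structured families~\cite{KNRS,Rei,JLee,BSW,HLee}. For bipartite $H$ it would follow from Sidorenko's conjecture. That conjecture was recently disproved~\cite{OAI}, but it does give the right order for the exponent~\cite{CFS10}. We show that local density gives the right order for non-bipartite graphs as well. In Corollary~\ref{cor:local} we obtain $t(H,W)\ge p^{8|E(H)|}$ for every regular graph $H$. In Theorem~\ref{thm:local} we obtain $t(H,W)\ge p^{O(|E(H)|)}$ whenever the degeneracy of $H$ is within a constant factor of its average degree.

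Our main result, Theorem~\ref{thm:main}, needs no hereditary assumption. It says that the density of the single clique $K_{4\Delta}$ controls the densities of all graphs of maximum degree $\Delta$, and forces copies of such graphs on linearly many vertices. Since every edge coloring contains many monochromatic cliques, this gives \eqref{eq:ramsey}.

The problem behind \eqref{eq:ramsey} goes back to Burr and Erd\H{o}s~\cite{BE}. Chv\'atal, R\"odl, Szemer\'edi and Trotter~\cite{CRST} proved that $r(H)\le c(\Delta)n$, with $c(\Delta)$ of tower type. Graham, R\"odl and Ruci\'nski~\cite{GRR} showed that the best constant satisfies $2^{\Omega(\Delta)}\le c(\Delta)\le 2^{O(\Delta\log^2\Delta)}$. For bipartite $H$ the bound $2^{O(\Delta)}$ was obtained by Conlon~\cite{Con} and by Fox and Sudakov~\cite{FS09}. For general $H$, the best bounds known to us were $2^{O(\Delta\log\Delta)}$ for two colors~\cite{CFS12} and $2^{O_q(\Delta^2)}$ for $q\ge3$ colors~\cite{FS09}; see the survey~\cite{CFS15}. Corollary~\ref{cor:ramsey} gives $2^{O_q(\Delta)}$ for every $q$.

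Finally, Lee~\cite{Lee} proved the Burr--Erd\H{o}s conjecture that $d$-degenerate graphs have linear Ramsey numbers. His constant is $2^{d2^{O(\chi)}}$ for large graphs of chromatic number $\chi$, which can be doubly exponential in $d$. In Corollary~\ref{cor:degenerate} we reduce it to $2^{O(d\chi)}$, with a short proof.

\section{Notations and Preliminary Results}

We write $[m]:=\{1,\ldots,m\}$ and $z_{<i}:=(z_1,\ldots,z_{i-1})$. For a finite graph $G$, the density $t(F,G)$ is the probability that a uniformly random map $V(F)\to V(G)$ is a homomorphism. For every graphon $W$ there are graphs $G_j$ with $t(F,G_j)\to t(F,W)$ for all $F$~\cite{LS}. A graph is \emph{$d$-degenerate} if its vertices can be ordered so that each has at most $d$ earlier neighbors.

We denote the $q$-color Ramsey number by $r(H;q)$. The number $r(H,K_s)$ is the least $N$ such that every graph on $N$ vertices contains a copy of $H$ or an independent set of size $s$. We use the classical bounds (see~\cite{GG})
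\begin{equation}\label{eq:ES}
r(K_m;q)\le\frac{(q(m-1))!}{((m-1)!)^q}\le q^{q(m-1)-1},\qquad r(K_m,K_s)\le\binom{m+s-2}{m-1}\le s^{m-1},
\end{equation}
valid for $m,q,s\ge2$. The next two lemmas are standard, and they are our two sources of cliques.

\begin{lemma}\label{lem:averaging}
Let $N\ge R\ge m$, and consider $q$ families of $m$-subsets of $[N]$. If every $R$-subset of $[N]$ contains a member of some family, then one of the families $\cF$ satisfies $m!\,|\cF|/N^m\ge q^{-1}\big(m/(eR)\big)^m$.
\end{lemma}

\begin{proof}
By double counting, the families have at least $\binom Nm/\binom Rm\ge(N/R)^m$ members in total. Now use $m!\ge(m/e)^m$.
\end{proof}

\begin{lemma}\label{lem:cliques}
If $W$ is locally $p$-dense and $f\ge0$ is bounded and measurable, then for every $m\ge1$,
$$\int_{[0,1]^m}\prod_{i}f(x_i)\prod_{i<j}W(x_i,x_j)\,dx\ \ge\ p^{\binom m2}\Big(\int f\Big)^m .$$
\end{lemma}

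\begin{proof}
The case $m=1$ is trivial. The case $m=2$ is a lemma of Reiher~\cite{Rei}, stated for graphons in~\cite[Section~2.2]{BSW}. For larger $m$ we may assume $\int f=1$. Put $g(x)=\int W(x,y)f(y)\,dy$. Applying the case $m-1$ to $W(x_1,\cdot)f$ bounds the integral below by $p^{\binom{m-1}2}\int fg^{m-1}$. Jensen's inequality and the case $m=2$ give $\int fg^{m-1}\ge(\int fg)^{m-1}\ge p^{m-1}$.
\end{proof}

\subsection{Entropy}

For random variables with finitely many values, $\Ent(X\mid Y)$ denotes conditional entropy and $I(X;Y\mid Z)=\Ent(X\mid Z)-\Ent(X\mid Y,Z)$ denotes conditional mutual information. Relative entropy is denoted by $D(\mu\|\nu)$, and logarithms are natural unless a base is shown. We use the chain rule and the fact that conditioning does not increase entropy. We also use that $I(X;Y,Y')\le I(X;Y)+I(X;Y')$ when $Y$ and $Y'$ are conditionally independent given $X$. Entropy is needed only in Section~\ref{sec:local}.

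\section{Main Results}

We begin with graphs of bounded degree. In the hypergraph statement below, $t(K_m,G)$ is the probability that $m$ independent uniform vertices of $G$ are distinct and span a complete hypergraph.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $\Delta\ge1$, and let $H$ be a graph with $n$ vertices and maximum degree at most $\Delta$.
\begin{itemize}
\item[(i)] For every graphon $W$ and every integer $m>2\Delta$,
$$t(H,W)\ge t(K_m,W)^{n/(m-2\Delta)} .$$
\item[(ii)] A graph $G$ on $N$ vertices contains a copy of $H$ whenever
\begin{equation}\label{eq:size}
n\le\frac{t(K_{4\Delta},G)^{1/(2\Delta)}}{20\Delta}\,N .
\end{equation}
\item[(iii)] Part (ii) also holds for $k$-uniform hypergraphs $G$ and $H$, provided that each vertex of $H$ shares an edge with at most $\Delta$ other vertices and the right-hand side of \eqref{eq:size} is divided by $2^\Delta$.
\end{itemize}
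\end{theorem}

The proof is given in Section~\ref{sec:main}.

\begin{remark}
Suppose that $H$ has no isolated vertices. Taking $W$ to be the indicator of $[0,\frac12]^2$ shows that the exponent in (i) cannot be smaller than $n/m$. It is therefore within a factor $2$ of optimal for every $m\ge4\Delta$. No inequality of this kind holds for $m\le\Delta$, since $H$ may be $K_{\Delta+1}$.
\end{remark}

We now deduce the bounds on Ramsey numbers.

\begin{corollary}\label{cor:ramsey}
Let $q,s\ge2$, and let $H$ be a graph with $n$ vertices and maximum degree at most $\Delta$, where $\Delta\ge1$.
\begin{itemize}
\item[(i)] $r(H;q)\le 10q\,r(K_{4\Delta};q)^2\,n\le q^{8q\Delta}n$. In particular, \eqref{eq:ramsey} holds.
\item[(ii)] $r(H,K_s)\le 10\,s^{8\Delta}n$.
\item[(iii)] A $3$-uniform hypergraph with $n$ vertices, each lying in at most $\Delta$ edges, has $q$-color Ramsey number at most $2^{2^{O_q(\Delta)}}n$.
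\end{itemize}
\end{corollary}

\begin{proof}
Let $R=r(K_{4\Delta};q)$ and $N=10qR^2n$, and color the edges of $K_N$ with $q$ colors. By Lemma~\ref{lem:averaging}, some color class $G$ satisfies
$$t(K_{4\Delta},G)^{1/(2\Delta)}\ge\frac1q\Big(\frac{4\Delta}{eR}\Big)^2\ge\frac{2\Delta^2}{qR^2}.$$
Hence \eqref{eq:size} holds, and $G$ contains $H$. By \eqref{eq:ES} we have $10qR^2\le 10q^{8q\Delta-2q-1}\le q^{8q\Delta}$, which proves (i).

For (ii), let $R=r(K_{4\Delta},K_s)$ and $N=10R^2n$. In a graph with no independent set of size $s$, every $R$ vertices contain a $K_{4\Delta}$, so the same computation applies with one family.

For (iii), each vertex shares an edge with at most $2\Delta$ others. Repeat the proof of (i) using Theorem~\ref{thm:main}~(iii) and $N=10q\,4^\Delta R^2n$, where $R$ is the $q$-color Ramsey number of the complete $3$-uniform hypergraph on $8\Delta$ vertices. Erd\H{o}s and Rado~\cite{ER} proved that $R\le2^{2^{O_q(\Delta)}}$.
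\end{proof}

For comparison, Alon, Krivelevich and Sudakov~\cite{AKS} obtained an exponent of order $\Delta\chi(H)$ in (ii). Conlon, Fox and Sudakov~\cite{CFS09} proved (iii) with $\Delta\log\Delta$ in place of $\Delta$.

Next we turn to the one-sided counting problem. Theorem~\ref{thm:main}~(i) with $m=4\Delta$ and Lemma~\ref{lem:cliques} with $f=1$ give the following.

\begin{corollary}\label{cor:local}
If $W$ is locally $p$-dense and $H$ has $n$ vertices and maximum degree $\Delta\ge1$, then $t(H,W)\ge p^{(4\Delta-1)n}$. In particular, $t(H,W)\ge p^{8|E(H)|}$ for every regular graph $H$.
\end{corollary}

At the cost of a larger constant, maximum degree can be replaced by degeneracy.

\begin{theorem}\label{thm:local}
If $W$ is locally $p$-dense and $H$ is a $d$-degenerate graph with $n$ vertices, then $t(H,W)\ge p^{1600\,dn}$.
\end{theorem}

We prove this in Section~\ref{sec:local}. The constant graphon shows that the order $dn$ cannot be improved.

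\begin{remark}
Suppose that \eqref{eq:hereditary} holds with $\ge$ in place of equality, for one graph $F$ that has an edge. Bounding all but one of the factors by $1$ shows that $W$ is locally $p^{|E(F)|}$-dense. Hence $t(H,W)\ge p^{O_F(dn)}$ for every $d$-degenerate $H$ with $n$ vertices. This is a one-sided counterpart of the Simonovits--S\'os theorem.
\end{remark}

Our last theorem, proved in Section~\ref{sec:degenerate}, embeds degenerate graphs of linear size.

\begin{theorem}\label{thm:degenerate}
Let $d\ge2$ and $2\le\chi\le d+1$, and let $H$ be a $d$-degenerate, $\chi$-colorable graph with $n$ vertices. A graph $G$ on $N$ vertices contains a copy of $H$ whenever
$$n\le 2^{-36}d^{-2}\,t(K_{8d\chi},G)^{2/(d\chi)}N .$$
\end{theorem}

\begin{corollary}\label{cor:degenerate}
Such a graph satisfies $r(H;q)\le q^{128qd\chi}n$ for every $q\ge2$. In particular, every $d$-degenerate graph with $n$ vertices has Ramsey number at most $2^{O(d^2)}n$.
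\end{corollary}

\begin{proof}
Let $m=8d\chi$, $R=r(K_m;q)$ and $N=qR^{16}n$. Since $m/e\ge5d$ and $5^{16}>2^{36}$, Lemma~\ref{lem:averaging} gives a color class $G$ with $t(K_m,G)^{16/m}\ge2^{36}d^2q^{-1}R^{-16}$. Now apply Theorem~\ref{thm:degenerate} and \eqref{eq:ES}.
\end{proof}

\subsection{Proof Technique: Letting each vertex wait}

Fix a typical clique $(z_1,\ldots,z_m)$ of $G$. We embed $H$ in rounds $i=m,m-1,\ldots,1$, placing an independent set in each round. A vertex placed in round $i$ is required to be adjacent to $z_1,\ldots,z_{i-1}$ and to the images of its placed neighbors. The vertex $z_i$ meets these requirements, so there is always a candidate. The difficulty is to find many candidates.

So far this resembles the nested form of dependent random choice used by Fox and Sudakov~\cite{FS09}; see also~\cite{FS11}. There the independent sets are the classes of a fixed proper coloring. Each class is given about $\Delta$ random vertices of its own, to ensure that all its members have many candidates. This leads to the exponent $\Delta\chi(H)$.

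The new idea is not to fix the coloring in advance. Each round uses just one vertex of the clique, and a vertex of $H$ that has few candidates waits for a later round. The following lemma shows that long waits are very rare.

\begin{lemma}\label{lem:poor}
Let $|V|=N$, and let $\mathcal Z\subseteq V^m$ have $\rho N^m$ elements, where $\rho>0$. For $i\in[m]$ and $z\in V^m$, let $C_i(z)\subseteq V$ depend only on $z_{<i}$. Given $\delta>0$, call $i$ \emph{poor} if $z_i\in C_i(z)$ and $|C_i(z)|<\delta N$. Then a uniformly random $z\in\mathcal Z$ has at least $b$ poor indices with probability at most $\binom mb\delta^b/\rho$.
\end{lemma}

\begin{proof}
First let $z$ be uniform in $V^m$. Whether $i$ is poor depends only on $z_1,\ldots,z_i$, and given $z_{<i}$ it has probability at most $\delta$. Hence $b$ specified indices are all poor with probability at most $\delta^b$. Take a union bound and condition on $z\in\mathcal Z$.
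\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

To treat graphs and hypergraphs together we use complexes. A \emph{complex} is a family of subsets of a finite vertex set that contains all singletons and is closed under taking subsets. A \emph{simplex} is a tuple of distinct vertices that form a member of the family. Two vertices are \emph{neighbors} if they form a simplex. A \emph{homomorphism} is a vertex map that takes simplices to simplices.

Let $\cH$ be a complex with $n$ vertices, each having at most $\Delta$ neighbors. For every vertex $v$, number its neighbors $w_1,\ldots,w_{\deg v}$, and define the \emph{type} of $v$ as
$$T_v:=\{Q\subseteq[\Delta]:|Q|\le1\}\ \cup\ \{Q\subseteq[\deg v]:\{v\}\cup\{w_a:a\in Q\}\in\cH\}.$$
If the members of $\cH$ have size at most $2$, then all vertices have the same type. This is the only case needed for graphs.

\begin{lemma}\label{lem:embed}
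Suppose that the vertices of $\cH$ have at most $\kappa$ different types. Let $m>2\Delta$, and let $\cK$ be a complex on an $N$-set $V$ with $\rho N^m$ simplices of length $m$. If $\delta>0$ satisfies
\begin{equation}\label{eq:delta}
\kappa\,(2\Delta m)^\Delta\binom m\Delta\,\delta^{m-2\Delta}<\rho,
\end{equation}
then there are at least $(\delta N/2)^n$ homomorphisms from $\cH$ to $\cK$. If moreover $n\le\delta N/2$, then one of them is injective.
\end{lemma}

We prove the lemma first and then deduce the theorem. The way we steer the embedding away from a sparse family of bad tuples follows~\cite{Con,FS09}.

\subsection{Proof of Lemma~\ref{lem:embed}}

Note that \eqref{eq:delta} implies $\delta<1$.

\medskip\noindent{\bf Choosing a simplex.} A \emph{pattern} is a sequence $s=(x_a,\ell_a)_{a\in[\Delta]}\in(V\times[m])^\Delta$. It will record where, and in which rounds, the neighbors of a vertex are placed. Given a type $T$, a pattern $s$ and $z\in V^m$, let $C_i(T,s,z)$ be the set of all $x\in V$ such that
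$$\big(z_{<i},\,x,\,(x_a)_{a\in Q}\big)\text{ is a simplex of }\cK\quad\text{for every }Q\in T\text{ with }\ell_a>i\text{ for all }a\in Q .$$
The case $Q=\emptyset$ is included. This set depends on $z$ only through $z_{<i}$. Call $s$ \emph{bad} for $T$ if at least $m-\Delta$ indices are poor for these sets, in the sense of Lemma~\ref{lem:poor}.

There are at most $\kappa(mN)^\Delta$ pairs $(T,s)$. By Lemma~\ref{lem:poor} and averaging, $\cK$ has a simplex $z=(z_1,\ldots,z_m)$ such that every type $T$ occurring in $\cH$ satisfies
\begin{equation}\label{eq:initial}
\frac{\#\{\text{patterns that are bad for }T\}}{N^\Delta}\le\frac{\kappa\, m^\Delta\binom m\Delta\delta^{m-\Delta}}{\rho}<\Big(\frac{\delta}{2\Delta}\Big)^\Delta .
\end{equation}
The last inequality is \eqref{eq:delta}. Fix this $z$.

\medskip\noindent{\bf The procedure.} We build a map $\phi$ in rounds $i=m,m-1,\ldots,1$. At any moment, every vertex $v$ has a \emph{partial pattern}. Its $a$-th position contains $(\phi(w_a),\ell)$ if the neighbor $w_a$ has been placed in round $\ell$. The position is empty if $w_a$ is unplaced or $a>\deg v$. Put
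$$\Phi_v:=\frac{\#\{\text{patterns that are bad for }T_v\text{ and extend the partial pattern of }v\}}{N^{\#\{\text{empty positions}\}}}.$$

Fill every empty position with a pair $(x,1)$, where the vertices $x$ are arbitrary, and let $s$ be the resulting pattern. Define $C_i(v):=C_i(T_v,s,z)$. This set depends only on the neighbors placed in rounds with index greater than $i$. Thus it is independent of the filling, and it does not change once round $i$ has begun.

In round $i$ we scan the unplaced vertices in a fixed order. We place $v$ if, at its turn,
\begin{itemize}
\item[(a)] no neighbor of $v$ has been placed in round $i$, and
\item[(b)] $|C_i(v)|\ge\delta N$.
\end{itemize}
Otherwise $v$ waits.

To choose the image of $v$, consider a neighbor $u$ of $v$. Call $x\in V$ \emph{harmful} for $u$ if entering $(x,i)$ in the position of $v$ would make $\Phi_u$ larger than $2\Delta/\delta$ times its present value. The average of the new value over $x\in V$ is at most the present value, so at most $\delta N/(2\Delta)$ vertices are harmful for $u$. By (b), at least $\delta N/2$ elements of $C_i(v)$ are harmful for no neighbor of $v$. Let $\phi(v)$ be any one of them.

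Each $\Phi_v$ changes at most $\Delta$ times, so \eqref{eq:initial} gives
\begin{equation}\label{eq:potential}
\Phi_v<1\qquad\text{for every $v$, at all times.}
\end{equation}
The procedure also maintains the following property.
\begin{itemize}
\item[$(*)$] If all vertices of a nonempty set $P\in\cH$ have been placed, the last of them in round $\ell$, then $\big(z_{<\ell},(\phi(w))_{w\in P}\big)$ is a simplex of $\cK$.
\end{itemize}
Indeed, let $v$ be the last vertex of $P$ to be placed. By (a), the other vertices of $P$ were placed in rounds with index greater than $\ell$. Hence $(*)$ is one of the conditions defining $C_\ell(v)$.

\medskip\noindent{\bf Every vertex is placed.} By $(*)$, and since $z$ is a simplex, we have $z_i\in C_i(v)$ for every $v$ and every $i$. Suppose that $v$ is still unplaced after round $1$. Condition (a) failed for $v$ in at most $\Delta$ rounds, so (b) failed in at least $m-\Delta$ rounds. The indices of these rounds are poor for every pattern obtained by filling the final partial pattern of $v$ with pairs $(x,1)$. All these patterns are therefore bad, which gives $\Phi_v\ge1$. This contradicts \eqref{eq:potential}.

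Thus every run of the procedure places all $n$ vertices, and $(*)$ shows that the result is a homomorphism. There are at least $\delta N/2$ choices at each placement. Different runs give different maps, because at the first step where they differ they assign different images to the same vertex. This proves the bound $(\delta N/2)^n$. If $n\le\delta N/2$, we can always choose an image that has not been used. \qed

\subsection{Deduction of Theorem~\ref{thm:main}}

For graphs $H$ and $G$, let $\cH$ be the complex generated by the vertices and edges of $H$, and let $\cK$ consist of the cliques of $G$. Then $\kappa=1$ and $\rho=t(K_m,G)$. We may assume $\rho>0$.

\medskip\noindent{\bf Part (i).} There is a constant $c>0$, depending only on $m$ and $\Delta$, such that $\delta=2c\rho^{1/(m-2\Delta)}$ satisfies \eqref{eq:delta}. Hence
$$t(H,G)\ge c^n\,t(K_m,G)^{n/(m-2\Delta)}$$
for every graph $G$. The $j$-th tensor power of $G$ has densities $t(F,G)^j$. Applying the inequality to this power, taking $j$-th roots and letting $j\to\infty$ removes the factor $c^n$. The inequality for graphons follows by passing to a limit.

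\medskip\noindent{\bf Part (ii).} For $m=4\Delta$ we have $(2\Delta m)^\Delta\binom m\Delta\le(32e\Delta^2)^\Delta<(10\Delta)^{2\Delta}$. So \eqref{eq:delta} holds with
$$\delta=\frac{(\rho/\kappa)^{1/(2\Delta)}}{10\Delta}.$$
Since $\kappa=1$, the condition $n\le\delta N/2$ is exactly \eqref{eq:size}.

\medskip\noindent{\bf Part (iii).} Let $\cH$ consist of the sets of vertices of $H$ in which every pair lies in an edge. Let $\cK$ consist of the sets of vertices of $G$ all of whose $k$-subsets are edges. A type is now determined by its members of size $2$, so we may take $\kappa=2^{\binom\Delta2}$, and $\kappa^{1/(2\Delta)}\le2^\Delta$. The same choice of $\delta$ gives an injective homomorphism from $\cH$ to $\cK$, which maps edges of $H$ to edges of $G$. \qed

\section{Proof of Theorem~\ref{thm:local}}\label{sec:local}

\restate{Theorem~\ref{thm:local}}{If $W$ is locally $p$-dense and $H$ is a $d$-degenerate graph with $n$ vertices, then $t(H,W)\ge p^{1600\,dn}$.}

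We construct a random homomorphism of large entropy from conditionally independent copies, a method used by Szegedy~\cite{Sze} for Sidorenko's problem. The graph $H$ is split into layers, and the waiting argument is applied to each layer. The single clique is replaced by a binary tree of cliques. This prevents a few vertices in the early layers from revealing too much about the clique used for a later layer.

\subsection{Reduction to a finite graph}

We may assume $d\ge1$ and $p<1$. Average $W$ over the cells of an $N\times N$ grid. The resulting step functions converge to $W$ in $L^1$ as $N\to\infty$, so it suffices to treat one of them, regarded as a matrix on $[N]$. By Lemma~\ref{lem:cliques}, this matrix, still denoted by $W$, satisfies $\sum_{x,y}\nu(x)\nu(y)W(x,y)\ge p$ for every probability distribution $\nu$ on $[N]$.

Taking $\nu$ uniform on one or two points gives $W(x,x)\ge p$ and $W(x,y)\ge2p-1$. If $p\ge2/3$, then $2p-1\ge p^3$, so $t(H,W)\ge p^{3dn}$ and we are done.

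Let $p<2/3$, and call $x$ and $y$ \emph{adjacent} if $W(x,y)\ge p^3$. This defines a graph $G$ with a loop at every vertex. It is locally $p^3$-dense, since $p-p^3\ge p^3$, and
\begin{equation}\label{eq:threshold}
t(H,W)\ge p^{3dn}\,t(H,G).
\end{equation}
In this section a \emph{clique} is a tuple of pairwise adjacent vertices, with repetitions allowed. Put
$$L:=3\log(1/p),\qquad m:=32d,\qquad a:=2mL .$$

\begin{lemma}\label{lem:exchangeable}
For every distribution $\nu$ on $[N]$ there is an exchangeable random clique $(y_0,\ldots,y_m)$ whose entries have distribution $\nu$ and which satisfies $I(y_0;y_1,\ldots,y_m)\le a$.
\end{lemma}

\begin{proof}
Work on the support of $\nu$, and let $k=2m$. For an exchangeable distribution $\mu$ on cliques $(y_0,\ldots,y_{k-1})$ and a real function $f$, set
$$\Psi(\mu,f):=D(\mu\|\nu^k)+k\big(\E_\nu f-\E_\mu f(y_0)\big).$$
Given $f$, let $Y$ be the sum of $\prod_i e^{f(y_i)}\nu(y_i)$ over all cliques, and let $\mu$ be proportional to these weights. Lemma~\ref{lem:cliques} and Jensen's inequality give $\log Y\ge-\binom k2L+k\E_\nu f$. Hence $\Psi(\mu,f)=k\E_\nu f-\log Y\le\binom k2L$.

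The function $\Psi$ is affine in $f$. It is continuous and convex in $\mu$, which ranges over a compact convex set. By the minimax theorem~\cite{Sion}, a single $\mu$ satisfies $\Psi(\mu,f)\le\binom k2L$ for all $f$. Its marginals must then equal $\nu$, and by exchangeability
$$\binom k2L\ge D(\mu\|\nu^k)=\sum_{i=1}^{k-1}I(y_0;y_1,\ldots,y_i)\ge m\,I(y_0;y_1,\ldots,y_m).$$
Keep the first $m+1$ entries.
\end{proof}

\subsection{A tree of cliques}

Fix one such random clique for each $\nu$. Let $x$ be uniform on $[N]$. We define the joint distribution of $x$ and a random object $\Gamma_j=(P_j,Z_j)$ recursively. The object $P_0$ is empty. For $j\ge1$, the object $P_j$ is a pair of copies of $\Gamma_{j-1}$ that are conditionally independent given $x$. Choose $Z_j=(z_1,\ldots,z_m)$ so that, given $P_j$, the tuple $(x,z_1,\ldots,z_m)$ is the clique of Lemma~\ref{lem:exchangeable} for the conditional distribution of $x$ given $P_j$.

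Thus $\Gamma_j$ is a complete binary tree of height $j$ with a clique at each node. It has the following properties.
\begin{itemize}
\item[(a)] The vertex $x$ is adjacent to every entry of $\Gamma_j$, by induction. Since $(z_i,P_j)$ is distributed as $(x,P_j)$, each $z_i$ is adjacent to every entry of $P_j$.
\item[(b)] We have $I(x;\Gamma_0)\le a$ and $I(x;\Gamma_j)\le2I(x;\Gamma_{j-1})+a$. Hence $I(x;\Gamma_j)\le2^{j+1}a$.
\item[(c)] For $j\le h$, the subtrees of $\Gamma_h$ of height $j$ are conditionally independent copies of $\Gamma_j$ given $x$.
\item[(d)] The distribution of $(x,\Gamma_j)$ is invariant under the automorphisms of the tree. Indeed, by induction this holds for $(x,P_j)$. So an automorphism does not change the conditional distribution of $x$ given $P_j$, which determines how $Z_j$ is drawn.
\end{itemize}

\subsection{The random homomorphism}

Let $U_0$ be the set of vertices of $H$ of degree at most $8d$. Delete it, define $U_1$ in the same way in the remaining graph, and continue until $V(H)=U_0\cup\cdots\cup U_h$. Every subgraph of $H$ has average degree at most $2d$, so $|U_j|\le4^{-j}n$. A vertex of $U_j$ has at most $8d$ neighbors in $U_{\ge j}:=U_j\cup\cdots\cup U_h$.

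Sample $\Gamma_h$, and from now on let $\Gamma_j=(P_j,Z_j)$ be its leftmost subtree of height $j$. We treat the layers in the order $j=h,\ldots,0$. For layer $j$, write $Z_j=(z_1,\ldots,z_m)$ and run rounds $i=m,\ldots,1$. In round $i$, scan the unplaced vertices $v\in U_j$, and let $S_v$ be the tuple of images of the placed neighbors of $v$. Place $v$ if none of its neighbors has been placed in this round and
\begin{equation}\label{eq:rule}
I(z_i;S_v\mid P_j,z_{<i})\le2^{j+1}a .
\end{equation}
Its image $x_v$ is drawn, using fresh randomness, from the conditional distribution of $z_i$ given $(P_j,z_{<i},S_v)$. The left-hand side of \eqref{eq:rule} is a number, so the order in which the vertices are placed is not random.

By induction, $x_v$ is adjacent to every entry of $(P_j,z_{<i},S_v)$. Indeed, the corresponding statement for earlier rounds shows that $z_i$ is adjacent to the entries of $S_v$. It is adjacent to the other entries by (a) and because $Z_j$ is a clique, and $x_v$ inherits these adjacencies.

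By exchangeability and (b), we have $\Ent(z_i\mid P_j,z_{<i})\ge\Ent(x\mid\Gamma_j)\ge\log N-2^{j+1}a$. Together with \eqref{eq:rule}, this gives
\begin{equation}\label{eq:cost}
\Ent(x_v\mid\Gamma_h,\text{ all earlier images})=\Ent(z_i\mid P_j,z_{<i},S_v)\ge\log N-2^{j+2}a .
\end{equation}

We also need a symmetry of the construction. Consider an automorphism of the tree of $\Gamma_j$, extended by the identity to the tree of $\Gamma_h$. It preserves the joint distribution of $\Gamma_h$ and the images of the vertices in $U_{\ge j}$. Before any vertex is placed, this is (d). For $j'\ge j$ the automorphism fixes $Z_{j'}$ and permutes the entries of $P_{j'}$. So if the invariance holds before a placement in layer $j'$, then the conditional distribution used in that placement is invariant too, and the invariance holds afterwards.

\begin{claim}\label{claim:information}
If $S$ consists of the images of $k$ placed vertices of $U_{\ge j}$, then $I(S;\Gamma_j)\le6k\,2^ja$.
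\end{claim}

\begin{proof}
We use induction on $k$, for all $j$ at once. The case $k=0$ is trivial. Let $w$ be the last of the $k$ vertices to be placed, say $w\in U_\ell$. Let $S'$ consist of the images of the others, all of which lie in $U_{\ge\ell}$. By the induction hypothesis and \eqref{eq:cost},
$$I(S;\Gamma_\ell)=I(S';\Gamma_\ell)+I(x_w;\Gamma_\ell\mid S')\le6(k-1)2^\ell a+2^{\ell+2}a=(6k-2)2^\ell a .$$
Let $T_1,\ldots,T_b$, where $b=2^{\ell-j}$, be the subtrees of $\Gamma_\ell$ of height $j$. By the symmetry above, each $(S,T_i)$ is distributed as $(S,\Gamma_j)$. By (c), we have $\Ent(T_1,\ldots,T_b)\ge b\,\Ent(\Gamma_j\mid x)$. Therefore
$$I(S;\Gamma_\ell)\ge\Ent(T_1,\ldots,T_b)-\sum_{i=1}^b\Ent(T_i\mid S)\ge b\big(I(S;\Gamma_j)-I(x;\Gamma_j)\big).$$
Using (b), we conclude that $I(S;\Gamma_j)\le(6k-2)2^ja+2^{j+1}a=6k\,2^ja$.
\end{proof}

Suppose that some $v\in U_j$ is unplaced after the $m$ rounds of its layer. Let $S$ consist of the images of its neighbors placed by that time; there are at most $8d$ of them. Then \eqref{eq:rule} failed in at least $m-8d=24d$ rounds, and in each round $S_v$ was a subtuple of $S$. By the chain rule,
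$$I(S;\Gamma_j)\ge\sum_{i=1}^mI(z_i;S\mid P_j,z_{<i})>24d\cdot2^{j+1}a=6\cdot8d\cdot2^ja .$$
This contradicts Claim~\ref{claim:information}.

So every vertex is placed, and $(x_v)_{v\in V(H)}$ is a random homomorphism from $H$ to $G$. By \eqref{eq:cost}, its entropy is at least
$$n\log N-\sum_{j\ge0}4^{-j}n\cdot2^{j+2}a=n\log N-8an .$$
Entropy is at most the logarithm of the size of the support, so $t(H,G)\ge e^{-8an}=p^{1536\,dn}$. The theorem now follows from \eqref{eq:threshold}. \qed

\section{Proof of Theorem~\ref{thm:degenerate}}\label{sec:degenerate}

\restate{Theorem~\ref{thm:degenerate}}{Let $d\ge2$ and $2\le\chi\le d+1$, and let $H$ be a $d$-degenerate, $\chi$-colorable graph with $n$ vertices. A graph $G$ on $N$ vertices contains a copy of $H$ whenever $n\le 2^{-36}d^{-2}\,t(K_{8d\chi},G)^{2/(d\chi)}N$.}

The random greedy embedding, the random partition of $G$, and the use of negative moments of common neighborhoods are ideas of Lee~\cite{Lee}. The improvement comes from obtaining all $\chi$ target sets at once from one random clique. Put $V:=V(G)$ and
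$$m:=8d\chi,\qquad\beta:=\tfrac14\,t(K_m,G)^{2/m},\qquad K:=2^{10}d^2 .$$
The hypothesis then reads
\begin{equation}\label{eq:hyp}
2^{10}\beta^{-8}n\le N/K .
\end{equation}

\subsection{The target sets}

Start with the family $\cF$ of all $m$-cliques of $G$. An \emph{extension} of a set $Q$ is a vertex $x\notin Q$ such that $Q\cup\{x\}$ lies in a member of $\cF$. As long as some $Q$ with $|Q|<m/2$ lies in a member of $\cF$ and has fewer than $\beta N$ extensions, delete all members containing $Q$. Each $Q$ is used at most once, so the number of deleted cliques is at most
$$\sum_{i<m/2}\frac{N^i}{i!}\cdot\frac{(\beta N)^{m-i}}{(m-i)!}<\frac{2^m\beta^{m/2}N^m}{m!}=\frac{t(K_m,G)N^m}{m!}.$$
The last expression is the initial size of $\cF$. Hence the final family is nonempty.

Choose uniformly a tuple of $m/2=4d\chi$ distinct vertices that lie in a member of the final family. Split it into consecutive blocks $Z_1,\ldots,Z_\chi$ of length $4d$. Let $B_i$ be the common neighborhood of the vertices in the blocks other than $Z_i$. For a tuple $S$ of vertices, let $C_i(S)$ be the set of its common neighbors in $B_i$, and define
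$$\omega_i(S):=\begin{cases}N/|C_i(S)|&\text{if }Z_i\subseteq C_i(S),\\ 0&\text{otherwise.}\end{cases}$$
The other blocks determine $C_i(S)$. Given these blocks, $Z_i$ is uniform on a set of at least $(\beta N)^{4d}$ tuples, of which at most $|C_i(S)|^{4d}$ lie in $C_i(S)$. Thus $\E\,\omega_i(S)^{4d}\le\beta^{-4d}$ for every $S$. Since $\chi(d+1)\le4^d$, we can fix the blocks so that
\begin{equation}\label{eq:moment}
\frac1{N^j}\sum_{S\in V^j}\omega_i(S)^{4d}\le A:=(4\beta^{-4})^d\qquad\text{for all }i\in[\chi]\text{ and }0\le j\le d .
\end{equation}

Next we reserve room for tuples with few common neighbors.

\begin{claim}\label{claim:partition}
There is a partition $V=V_0\cup V_1\cup\cdots$ with the following property. If $S$ has length at most $d$ and $\omega=\omega_i(S)$ satisfies $0<\omega^4\le N/K$, then
$$\big|C_i(S)\cap V_{\lfloor\log_2\omega\rfloor}\big|\ge\frac N{4\omega^2}.$$
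\end{claim}

\begin{proof}
Put each vertex in $V_b$ with probability $2^{-b-1}$, independently. The size in question is binomial with mean $\mu\ge N/(2\omega^2)\ge16d\sqrt N$. By Chernoff's inequality, it is below $\mu/2$ with probability at most $e^{-\mu/8}\le e^{-2d\sqrt N}<(4N)^{-d}$. There are at most $(4N)^d$ pairs $(i,S)$.
\end{proof}

\subsection{The embedding}

Fix a proper coloring $c:V(H)\to[\chi]$, and process the vertices of $H$ in an order in which each has at most $d$ earlier neighbors. Each vertex $v$ will be mapped into $B_{c(v)}$. When $v$ is reached, let $S_v$ be the tuple of images of its earlier neighbors, and put $\omega_v:=\omega_{c(v)}(S_v)$. These images lie in sets $B_i$ with $i\ne c(v)$, so they are adjacent to all of $Z_{c(v)}$. Hence $\omega_v\ge1$.

If the sum of $\omega_u^4$ over $v$ and all earlier vertices exceeds $N/K$, stop, and set $\omega_u:=0$ for all later vertices $u$. Otherwise let $b=\lfloor\log_2\omega_v\rfloor$, and map $v$ to a uniformly random unused vertex of $C_{c(v)}(S_v)\cap V_b$.

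Every vertex $u$ already mapped into $V_b$ has $\omega_u>\omega_v/2$. So the number of such vertices is at most
$$\frac4{\omega_v^2}\sum_{u\text{ before }v}\omega_u^2\le\frac{4N}{K\omega_v^2}\le\frac N{8\omega_v^2}.$$
By Claim~\ref{claim:partition}, at least $N/(8\omega_v^2)$ choices remain. Thus, given the past, the image of $v$ takes any particular value with probability at most $8\omega_v^2/N$.

\begin{claim}\label{claim:moments}
Every vertex $v$ satisfies $\E\,\omega_v^{2d}\le M:=8^dA$.
\end{claim}

\begin{proof}
We use induction along the order. Let $w_1,\ldots,w_j$ be the earlier neighbors of $v$, listed in order. Let $\mathcal E$ be the event that $v$ is reached, and put $\Lambda:=\prod_{l=1}^j8\omega_{w_l}^2$. For every $f:V^j\to[0,\infty)$,
$$\E\big[\mathbf 1_{\mathcal E}\,f(S_v)/\Lambda\big]\le\frac1{N^j}\sum_{S\in V^j}f(S).$$
To see this, enlarge $\mathcal E$ to the event that $w_j$ is placed, and condition on the history just before the image of $w_j$ is drawn. This history determines both that event and $\Lambda$. The bound $8\omega_{w_j}^2/N$ then cancels the last factor of $\Lambda$ and replaces the last argument of $f$ by a uniform vertex. Repeat for $w_{j-1},\ldots,w_1$.

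Taking $f=\omega_{c(v)}^{4d}$ and using \eqref{eq:moment} gives $\E[\mathbf 1_{\mathcal E}\,\omega_v^{4d}/\Lambda]\le A$. H\"older's inequality and the induction hypothesis give $\E\Lambda\le8^jM^{j/d}\le8^dM$. Finally, by the Cauchy--Schwarz inequality, $\E\,\omega_v^{2d}\le(A\cdot8^dM)^{1/2}=M$.
\end{proof}

Since $d\ge2$, Claim~\ref{claim:moments} gives $\E\,\omega_v^4\le M^{2/d}=2^{10}\beta^{-8}$. By \eqref{eq:hyp}, some outcome has $\sum_v\omega_v^4\le N/K$. In this outcome the procedure never stops, so it produces a copy of $H$ in $G$. \qed

\section{Concluding Remarks}

Theorem~\ref{thm:local} gives an exponent of the right order unless $H$ has a subgraph of much larger average degree than $H$ itself. We have not been able to remove this exception, but we expect that it can be removed.

\begin{conjecture}
There is an absolute constant $C$ such that $t(H,W)\ge p^{C|E(H)|}$ for every graph $H$ and every locally $p$-dense graphon $W$.
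\end{conjecture}

Corollary~\ref{cor:ramsey} and the lower bound of~\cite{GRR} show that the best constant in the Chv\'atal--R\"odl--Szemer\'edi--Trotter theorem is $2^{\Theta(\Delta)}$. For $d$-degenerate graphs, the best constant now lies between $2^{\Omega(d)}$ and $2^{O(d^2)}$, and we do not know whether $2^{O(d)}$ suffices; see~\cite{CFS15,Lee} for this question. The argument of Section~\ref{sec:local} does not decide it. That argument loses entropy $O(d\log(1/p))$ per vertex on average, but it loses much more at the few vertices in the highest layers.

\end{document}
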